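# Feller's boundary problem for measurable oblique reflection: existence, classification and non-uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** On an interval, an extension of a diffusion is determined by its Feller boundary condition. We show that this fails for Brownian motion in every smooth bounded domain of dimension at least three, already for a first-order, uniformly oblique boundary condition with measurable coefficients. We also prove what replaces it. For every such condition, the strong Markov solutions are in bijection with a nonempty convex set of solutions of the adjoint equation, and we give the exact domain of each generator. As an application, the critical equation $dY=b(Y)\,dt+dZ$ with Cauchy noise has a weak solution for every bounded Borel $b$, but uniqueness in law can fail in every dimension at least two.

## 1. Introduction

Feller [F] found all boundary conditions for one-dimensional diffusions. Following Itô–McKean, Itô and Rogers, Yano [Y] described all extensions of a minimal diffusion on an interval and proved that their generators are characterized by Feller's conditions. Wentzell [W] found the multidimensional form of these conditions. Its basic case is oblique reflection, which we study with no regularity assumption on the direction.

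Throughout, $D\subset\mathbb R^d$, $d\ge2$, is a bounded connected $C^\infty$ domain or the half-space $\mathbb H=\{x_d>0\}$. Put $M=\partial D$ and $n=d-1$, and let $\nu$ be the inward unit normal. A *field* is a bounded Borel tangent vector field $b$ on $M$, with supremum norm $\|b\|$. A *smooth field* is one of class $C_c^\infty$. The boundary condition $(\nu+b)\cdot\nabla u=0$ corresponds to the equation

$$X_t=x+B_t+\int_0^t(\nu+b)(X_s)\,dL_s,\qquad X_t\in\overline D. \tag{1.1}$$

Here $B$ is a Brownian motion in some filtration, and $X,L$ are continuous and adapted. The process $L$ starts at $0$, is nondecreasing, and increases only when $X\in M$.

A *solution* from $x$ is the law of such an $X$. A *Markov solution* is a Borel family $Q=(Q_x)_{x\in\overline D}$ of solutions with the strong Markov property. Using the Prokhorov metric for laws on path space, set
$$\operatorname{dist}(Q,Q')=\sup_x e^{-|x|}\operatorname{Prok}(Q_x,Q'_x).$$

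### Previous results

* For Lipschitz fields, (1.1) is well posed [SV1, Wa, DI]. We write $P^a$ for the Markov solution for a smooth field $a$.
* In $\mathbb H$, the boundary trace of $X$ solves
$$dY_t=b(Y_t)\,dt+dZ_t, \tag{1.2}$$
where $Z$ is the isotropic Cauchy process in $\mathbb R^n$. This equation is critical, since drift and noise have the same order. It is weakly well posed for bounded continuous $b$, by Tanaka–Tsuchiya–Watanabe [TTW] for $n=1$, and by Komatsu [Ko] and Chaudru de Raynal–Menozzi–Priola [CMP] in general. The method of [CMP] requires small local oscillation of $b$.
* In the plane, non-smooth boundary conditions were studied by Tsuchiya [T] and by Burdzy–Chen–Marshall–Ramanan [BCMR]. The latter allow arbitrary measurable angles and parametrize the processes by a stationary density and a rotation number. They suggest stationary densities and rotations as an approach to higher dimensions, which they leave open.

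To my knowledge, neither existence nor uniqueness has been settled for general bounded measurable $b$ when $d\ge3$.

### New results

**Theorem 1 (boundary Krylov estimate and existence).**

(a) For every $K$ there are $p=p(d,K)<\infty$ and $C=C(D,K)$ such that every solution with $\|b\|\le K$ satisfies
$$\mathbb E\int_0^\infty e^{-t}|f(X_t)|\,dL_t\le C\|f\|_{L^p(M)}\quad\text{for all Borel }f. \tag{1.3}$$

(b) Every field has a Markov solution. Every Markov solution is Feller, in the sense that $x\mapsto Q_x$ is continuous.

For bounded $D$, let $\Pi\mu$ be the Poisson integral of a measure $\mu$ on $M$. Let $\mathcal S(b)$ be the convex set of finite measures $\mu\ge0$ with $\int_D\Pi\mu\,dx=1$ and
$$\int_M(\nu+b)\cdot\nabla u\,d\mu=0\quad\text{for all harmonic }u\in C^\infty(\overline D). \tag{1.4}$$

**Theorem 2 (classification).** Let $D$ be bounded and let $b$ be any field.

(a) Each Markov solution $Q$ has a unique invariant probability. It equals $\Pi\mu\,dx$ for some $\mu\in\mathcal S(b)$, and $Q\mapsto\mu$ is a bijection from the Markov solutions onto $\mathcal S(b)$.

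(b) The generator on $C(\overline D)$ of the solution corresponding to $\mu$ is $\frac12\Delta$. With $\rho=\Pi\mu$, its domain consists of the $u\in C(\overline D)$ such that $\Delta u\in C(\overline D)$, $\int_D|\nabla u|^2\rho\,dx<\infty$, and
$$\int_D\Delta(uf)\,\rho\,dx+\int_Mu\,(\nu+b)\cdot\nabla f\,d\mu=0\quad\text{for all }f\in C^\infty(\overline D). \tag{1.5}$$

(c) Every Markov solution is a limit of processes $P^{b_k}$ with smooth, uniformly bounded $b_k$.

(d) If $\mathcal S(b)$ is a single point, uniqueness in law holds from every starting point. Otherwise there is a continuum of Markov solutions, and any two of them differ from every starting point.

Laplacians in (b) are distributional in $D$. For $u\in C^\infty(\overline D)$, condition (1.5) says that $(\nu+b)\cdot\nabla u=0$ $\mu$-a.e.; see (4.1).

The second alternative in (d) does occur. In fact, a single boundary condition can imitate all smooth ones of a given size.

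**Theorem 3 (flexibility).** Let $d\ge3$ and $K>0$. There is $K_*=K_*(d,K)$ such that, for every $D$ and every $\varepsilon>0$, some field $b$ has the following properties.

1. $\|b\|\le K_*$, $b$ has compact support, and $b$ is $C^\infty$ outside a compact set $\Sigma$ of surface measure zero.
2. For **every** smooth field $a$ with $\|a\|\le K$, there is a Markov solution $Q^a$ for the field $b$ with $\operatorname{dist}(Q^a,P^a)<\varepsilon$.

By (1.3), no solution accumulates local time on $\Sigma$. The values of $b$ there play no role.

**Corollary 4.**

(a) Every bounded smooth domain of dimension $d\ge3$ carries a field with a continuum of Markov solutions. In the unit disc, uniqueness in law holds for every field.

(b) For every $n\ge1$ and every bounded Borel $b$, equation (1.2) has a weak solution from every point. For $n\ge2$ there is a bounded, compactly supported $b$ for which uniqueness in law fails from every point. It fails even among solutions that spend zero time in each Lebesgue null set.

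Wentzell conditions with second-order or jump terms are not treated here.

### Sources of the methods

Iterated homogenization was used by Nadirashvili [N] and Safonov [S] to prove non-uniqueness for measurable second-order coefficients. In Theorem 3 the interior operator is the Laplacian, and the mechanism is the nonlocality of the Hilbert transform.

Proposition 3.1 is in the spirit of higher integrability results for PDE-constrained measures [ADHRS, GRS]. Estimates for oblique derivative problems also appear in [KN], which I have not been able to compare with Theorem 1(a). Lemma 2.2 is a probabilistic form of known Hölder estimates [L]. Identity (4.1) is the usual basic adjoint relationship; see [KR] for well-posed problems. Section 4 uses a commutator argument of DiPerna–Lions type and Rubio de Francia's iteration.

## 2. Preliminaries

Let $\delta$ be a smooth, concave, nondecreasing function of $\operatorname{dist}(x,M)$ that equals this distance near $M$ and is constant outside a thin tubular neighbourhood. Then $\delta\in C^\infty(\overline D)$, $|\nabla\delta|\le1$, and $0<\delta\le\operatorname{dist}(\cdot,M)$ in $D$.

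For bounded $D$ we use the following classical facts [GT, Ta].

* The Poisson kernel satisfies $\Pi(x,z)\asymp\delta(x)|x-z|^{-d}$.
* The Dirichlet-to-Neumann map $N\varphi=-\partial_\nu\Pi\varphi$ is a self-adjoint classical pseudodifferential operator of order one.
* Operators of order zero are bounded on $L^q(M)$ for $1<q<\infty$, and on $C^\gamma(M)$ for $0<\gamma<1$.

In this section all fields satisfy $\|b\|\le K$, and constants may depend on $D$ and $K$.

**Lemma 2.1.** For $0\le t-s\le1$ and small $\eta>0$,
$$\mathbb E\sup_{s\le u\le t}|X_u-X_s|^4+\mathbb E(L_t-L_s)^4\le C(t-s)^2, \tag{2.1}$$
$$\mathbb E\int_0^te^{-\delta(X_s)/\eta}ds\le C_t\eta,\qquad \mathbb E\Big|L_t-\frac1{2\eta}\int_0^te^{-\delta(X_s)/\eta}ds\Big|\le C_t\eta^{1/2}, \tag{2.2}$$
where (2.2) holds for every $t\ge0$.

*Proof.* Itô's formula gives
$$\delta(X_t)=\delta(x)+\int_0^t\nabla\delta\cdot dB+\tfrac12\int_0^t\Delta\delta\,ds+L_t.$$
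By Skorokhod's lemma, increments of $L$ are bounded by the oscillation of the sum of the two integrals. This gives (2.1).

Itô's formula for $\eta e^{-\delta/\eta}$ gives
$$\tfrac12\int_0^te^{-\delta/\eta}\big(\eta^{-1}|\nabla\delta|^2-\Delta\delta\big)ds=L_t+\int_0^te^{-\delta/\eta}\nabla\delta\cdot dB+O(\eta).$$
Since $|\nabla\delta|=1$ near $M$, taking expectations proves the first bound in (2.2). The second then follows from the Itô isometry. ∎

Thus $X$ spends zero time on $M$. Moreover, $L$, and hence $B$, is an adapted additive functional of $X$, given by the same formula for all solutions. Solutions are therefore stable under mixing, and under conditioning and concatenation at stopping times.

**Lemma 2.2.** Markov solutions are Feller. Every sequence of Markov solutions with fields bounded by $K$ has a subsequence converging in $\operatorname{dist}$ to a Feller, hence strong Markov, family. Two Markov solutions that agree from one starting point are equal.

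*Proof.* Let $R_\alpha$ be the resolvent and let $u=R_\alpha g$ with $|g|\le1$. Fix $x_0\in\overline D$ and a small $r$. Let $\tau$ be the minimum of $2r^2$ and the exit time from $B(x_0,C_1r)$. The strong Markov property gives $|u(x)-\mathbb E_xu(X_\tau)|\le4r^2$.

We claim that, for large $C_1$, the laws of $X_\tau$ from all $x\in B(x_0,r)\cap\overline D$ dominate a common measure of mass $c>0$.

Near $M$ we have $\delta(X_t)\ge W_t-Ct$ for a linear Brownian motion $W$. Combine this with (2.1). With probability bounded below, $X$ stays in $B(x_0,C_2r)$ until time $r^2$ and is then at distance at least $r$ from $M$. Away from $M$ the same statement is immediate.

Any two such points are joined by a curve of length $O(r)$ at distance at least $cr$ from $M$. The process is a Brownian motion until it next hits $M$. So, after a further time $r^2$, its density on the event of not leaving $B(x_0,C_1r)$ is at least $cr^{-d}$ on one fixed ball of radius $r/2$. This proves the claim.

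Hence
$$\operatorname{osc}_{B(x_0,r)}u\le(1-c)\operatorname{osc}_{B(x_0,2C_1r)}u+8r^2,$$
and $u$ has a Hölder bound depending only on $\alpha,D,K$.

The functions $R_{\alpha_1}(g_1R_{\alpha_2}(g_2\cdots R_{\alpha_m}g_m))$, with $g_i\in C_b$, are therefore equicontinuous over all the Markov solutions considered. They are the expectations of a law-determining class of bounded continuous path functionals. Together with tightness from (2.1), this makes the maps $x\mapsto Q_x$ locally equicontinuous. Arzelà–Ascoli gives the subsequence. The Markov property passes to the limit because the semigroups converge locally uniformly.

Finally, suppose $Q_x=Q'_x$. Then $Q_y=Q'_y$ for almost every $y$ under the law of $X_t$, for each $t$. The supports of these laws have dense union, because $X$ enters $D$ and is Brownian there. Continuity gives $Q=Q'$. ∎

## 3. The boundary estimate and existence

**Proposition 3.1.** Let $D$ be a bounded smooth domain or the flat slab $\mathbb T^n\times(0,2)$. Let $\mu\ge0$ be a finite measure on $M$ and $j$ a tangent vector measure with $|j|\le K\mu$. Suppose that
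$$m:=N\mu+\operatorname{div}_Mj$$
is a finite measure. Then, for $q=1+c_d/(1+K^2)$, the measure $\mu$ has a density in $L^q(M)$ with norm at most $C(D,K)\big(\mu(M)+|m|(M)\big)$.

*Proof.* The classical facts of Section 2 also hold for the slab. Assume $\mu\ne0$ and $\mu(M)+|m|(M)=1$. Take $c_d>0$ small enough that $q\le4/3$ and $q<d/(d-1)$. Below, $O(1)$ denotes a quantity bounded in terms of $D$ and $K$.

Taking Poisson integrals componentwise, put
$$\rho=\Pi\mu,\qquad V=\Pi(\nu\mu-j),\qquad w=V/\rho,\qquad h=\operatorname{div}V.$$
Then $|w|^2\le1+K^2$. Since $\rho$ is positive and harmonic,
$$\delta|\nabla\rho|\le d\,\rho. \tag{3.1}$$

*Step 1: lower-order terms.* The function $\Gamma(x)=\int|x-z|^{1-d}\mu(dz)$ has $L^q(D)$ norm $O(1)$. Since $\nabla\delta$ is Lipschitz and equals $\nu$ on $M$, the kernel bound gives
$$\rho\le C\Gamma,\qquad \rho\,|w\cdot\nabla\delta-1|\le C\delta\Gamma. \tag{3.2}$$

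On $M$, a smooth vector field satisfies $\operatorname{div}V=\operatorname{div}_MV+\nu\cdot\partial_\nu V$. For smooth data, and then for measures by approximation, it follows that $h=\Pi h_0$, where
$$h_0=-m+(\operatorname{div}_M\nu)\mu+\sum_i[N,\nu_i](\nu_i\mu-j_i).$$
The commutators have order zero, so $h_0$ is a bounded functional on each $C^\gamma(M)$.

For $g\in C_c^\infty(D)$, solve $-\Delta f=g$ with $f|_M=0$. Then $\int hg=\langle h_0,\partial_\nu f\rangle$. The conjugate exponent $q'$ exceeds $d$, so $\|\partial_\nu f\|_{C^\gamma}\le C\|g\|_{q'}$ for $\gamma=1-d/q'$. Hence
$$\|h\|_{L^q(D)}=O(1). \tag{3.3}$$

*Step 2: Green's formula.* For small $\epsilon>0$, let $D_\epsilon=\{\delta>\epsilon\}$ and $\delta_\epsilon=\delta-\epsilon$. Define the finite quantities
$$S_0=\int_{\partial D_\epsilon}\rho^q,\qquad S_1=\int_{D_\epsilon}\delta_\epsilon\rho^{q-2}|\nabla\rho|^2,\qquad S_2=\int_{D_\epsilon}\delta_\epsilon\rho^q|\nabla w|^2.$$
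Green's formula reads $\int_{D_\epsilon}\delta_\epsilon\Delta F=\int_{\partial D_\epsilon}F+\int_{D_\epsilon}F\Delta\delta$. With $F=\rho^q$ it gives
$$S_0=q(q-1)S_1+O(1). \tag{3.4}$$

Both $\rho$ and $\rho w$ are harmonic, so
$$\Delta(\rho^q|w|^2)=q(q-1)\rho^{q-2}|\nabla\rho|^2|w|^2+2(q-1)\rho^{q-1}\nabla\rho\cdot\nabla|w|^2+2\rho^q|\nabla w|^2.$$
The middle term is at least $-\rho^q|\nabla w|^2-4(q-1)^2\rho^{q-2}|\nabla\rho|^2|w|^2$. Since $q\le4/3$, we get $\Delta(\rho^q|w|^2)\ge\rho^q|\nabla w|^2$. Therefore
$$S_2\le(1+K^2)S_0+O(1). \tag{3.5}$$

*Step 3: a Rellich identity.* Put $Y=\rho^{q-2}\big(|\nabla\rho|^2w-2(w\cdot\nabla\rho)\nabla\rho\big)$. Using $\Delta\rho=0$, we find
$$\operatorname{div}Y=(2-q)\rho^{q-3}|\nabla\rho|^2\,w\cdot\nabla\rho+\rho^{q-2}\Big(|\nabla\rho|^2\operatorname{div}w-2\sum_{i,k}\partial_iw_k\,\partial_i\rho\,\partial_k\rho\Big).$$
Also $w\cdot\nabla\rho=h-\rho\operatorname{div}w$. Expanding $\int_{D_\epsilon}\operatorname{div}(\delta_\epsilon^2Y)=0$ and using (3.1) gives
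$$S_1\le\int_{D_\epsilon}\delta_\epsilon\rho^{q-2}|\nabla\rho|^2|w\cdot\nabla\delta-1|+C_d\int_{D_\epsilon}\delta_\epsilon\rho^{q-2}|\nabla\rho|\big(|h|+\rho|\nabla w|\big).$$

By (3.1) and (3.2), the first integrand is at most $C\Gamma^q$, and the term containing $h$ is at most $C\Gamma^{q-1}|h|$. Both have integral $O(1)$, using (3.3). The last term is at most $C_d(S_1S_2)^{1/2}$. Hence $S_1\le C_d'S_2+O(1)$.

Combining this with (3.4) and (3.5),
$$S_0\le C_d'\,q(q-1)(1+K^2)\,S_0+O(1).$$
For small $c_d$, this gives $S_0=O(1)$ uniformly in $\epsilon$. The measures $\rho\,dS$ on $\partial D_\epsilon$ converge weakly to $\mu$, and the proposition follows. ∎

**Proof of Theorem 1(a).** Let $\mu(A)=\mathbb E\int_0^\infty e^{-t}1_A(X_t)\,dL_t$. Its mass is bounded by Lemma 2.1. For bounded $D$, apply Itô's formula to $e^{-t}u(X_t)$ with $u=\Pi\varphi$:
$$\Big|\int(N\varphi-b\cdot\nabla\varphi)\,d\mu\Big|=\Big|u(x)-\mathbb E\int_0^\infty e^{-t}u(X_t)\,dt\Big|\le2\|\varphi\|_\infty.$$
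Proposition 3.1 with $j=b\mu$ gives (1.3), with $p=q'$.

For $\mathbb H$, use periodic $\varphi$ and their bounded harmonic extensions. The images $\bar\mu,\bar\jmath$ of $\mu,b\mu$ on $\mathbb T^n$ satisfy $|\bar\jmath|\le K\bar\mu$. With $\Lambda=\sqrt{-\Delta}$, the measure $\Lambda\bar\mu+\operatorname{div}\bar\jmath$ has total variation at most $2$.

Put a copy of these measures on each face of the slab. On such symmetric data $N=\Lambda\tanh\Lambda$, which differs from $\Lambda$ by convolution with a smooth kernel. Proposition 3.1 therefore bounds $\|\bar\mu\|_{L^q(\mathbb T^n)}$. By positivity, this norm dominates $\|\mu\|_{L^q(\mathbb R^n)}$. ∎

**Lemma 3.2 (closure).** Let $(X^k,B^k,L^k)$ solve (1.1) for uniformly bounded fields $b_k$, from points $x_k\to x$. Suppose that a field $b$ satisfies
$$\int_0^t(b_k-b)(X^k_s)\,dL^k_s\to0\quad\text{in probability, for every }t. \tag{3.6}$$
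Then every limit point of the laws of $X^k$ is a solution for $b$ from $x$. Condition (3.6) holds if $b_k\to b$ almost everywhere.

*Proof.* The last assertion follows from (1.3), after localizing by tightness when $D=\mathbb H$.

By (2.1) and Skorokhod's representation, we may assume that the triples converge almost surely, locally uniformly, to $(X,B,L)$. Then $B$ is Brownian in their joint filtration. For continuous $f$,
$$\int_0^tf(X^k)\,dL^k\to\int_0^tf(X)\,dL.$$
Taking $f=\delta$ shows that $L$ increases only on $M$. Fatou's lemma gives (1.3) for the limit when $f\in C_c$, and hence for all Borel $f$.

Approximate $b$ almost everywhere by uniformly bounded continuous fields. Estimate (1.3), for the sequence and for the limit, shows that $\int_0^tb(X^k)dL^k\to\int_0^tb(X)dL$ in probability. With (3.6), this gives (1.1). ∎

Lemmas 2.2 and 3.2 imply the following.

**(★)** *If smooth, uniformly bounded fields $a_k$ converge almost everywhere to $b$, then $(P^{a_k})$ has limit points, and each is a Markov solution for $b$. If $b$ is smooth, then $P^{a_k}\to P^b$.*

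Every field has such an approximation, so Theorem 1(b) follows.

## 4. Proof of Theorem 2

Write $v=\nu+b$. If $f$ is smooth and vanishes on $M$, then $\partial_\nu f(z)=-\int_D\Pi(x,z)\Delta f(x)\,dx$. Every smooth function is the sum of such an $f$ and a harmonic function. So, with $\rho=\Pi\mu$, condition (1.4) is equivalent to
$$\int_D\Delta f\,\rho\,dx+\int_Mv\cdot\nabla f\,d\mu=0\quad\text{for all }f\in C^\infty(\overline D). \tag{4.1}$$
Let $\mathcal D_\mu$ be the domain described in Theorem 2(b).

### Step 1. The invariant measure

A Markov solution $Q$ is Feller on a compact space, so it has an invariant probability $\pi$. By Lemma 2.1, $\pi(M)=0$. Put
$$\mu(A)=2\,\mathbb E_\pi\int_0^11_A(X_t)\,dL_t. \tag{4.2}$$
Itô's formula gives $\int\Delta f\,d\pi+\int v\cdot\nabla f\,d\mu=0$. Harmonic $f$ give (1.4), and functions vanishing on $M$ give $\pi=\Pi\mu\,dx$. Thus $\mu\in\mathcal S(b)$.

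In particular, every invariant probability is equivalent to Lebesgue measure. Distinct ergodic measures are mutually singular, so $\pi$ is unique. It determines $\mu$ because $\Pi$ is injective.

### Step 2. The generator's domain is contained in $\mathcal D_\mu$

Let $u$ be in the domain of the generator $\mathcal G$. Dynkin's formula on interior balls gives $\mathcal Gu=\frac12\Delta u$ in $D$. Hence $u\in W^{2,r}_{\rm loc}(D)$ for every finite $r$.

Under $Q_\pi$, the process
$$m_t=u(X_t)-u(X_0)-\int_0^t\mathcal Gu(X_s)\,ds$$
is a continuous square-integrable martingale. Itô's formula for Sobolev functions gives $dm=\nabla u(X)\cdot dB$ while $X$ is in $D$. Therefore
$$\int_D|\nabla u|^2\rho\le\mathbb E_\pi m_1^2<\infty.$$

The bracket $\langle m,B\rangle$ is absolutely continuous in time, and $X$ spends zero time on $M$. Hence $d\langle m,B\rangle=\nabla u(X)\,dt$. Apply the product rule to $u(X_t)f(X_t)$ and take expectations. By stationarity and (4.2), the result is (1.5).

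### Step 3. The measure determines the generator

**Lemma 4.1.** If $\mu\in\mathcal S(b)$, $w\in\mathcal D_\mu$, and $\frac12\Delta w=\alpha w$ with $\alpha>0$, then $w=0$.

*Proof.* Subtract (4.1) for $f^2/2$ from (1.5) for $w$:
$$\int_D\big(2\alpha wf+2\nabla w\cdot\nabla f-|\nabla f|^2\big)\rho=\int_D(f-w)\Delta f\,\rho+\int_M(f-w)\,v\cdot\nabla f\,d\mu. \tag{4.3}$$
Let $T_tx=x+t\nabla\delta(x)$. For small $t$ and all $x\in\overline D$, the point $T_tx$ is at distance at least $t$ from $M$. We will insert $f=f_\epsilon:=w\circ T_\epsilon\in C^\infty(\overline D)$ into (4.3).

First, if $\operatorname{dist}(y,M)\ge t/2$, then
$$\int_{B(y,2t)\cap D}\rho\,dx+t\,\mu(B(y,2t))\le Ct^d\rho(y). \tag{4.4}$$
By linearity it suffices to check this when $\mu$ is a unit mass at $z$. If $|y-z|\ge4t$, the second term vanishes and $\Pi(\cdot,z)\le C\Pi(y,z)$ on the ball. Otherwise the left side is at most $Ct$, while $\Pi(y,z)\ge ct^{1-d}$.

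Interior estimates for the equation satisfied by $\nabla w$ give
$$\big(|\nabla w|^2+t^2|\nabla^2w|^2\big)(T_tx)\le Ct^{-d}\int_{B(T_tx,t/2)}|\nabla w|^2.$$
Let $\omega(s)=\int_{\{\delta<s\}}|\nabla w|^2\rho$. This function is bounded and tends to zero as $s\to0$. Fubini's theorem and (4.4) yield, for $0<\eta\le\infty$,
$$\int_{\{\delta<\eta\}}\big(|\nabla w|^2+t^2|\nabla^2w|^2\big)\circ T_t\ \rho\,dx\le C\omega(\eta+2t), \tag{4.5}$$
$$t\int_M|\nabla w|^2\circ T_t\,d\mu\le C\omega(2t). \tag{4.6}$$

Since $w$ is continuous on $\overline D$, we have $|f_\epsilon-w|\le\int_0^\epsilon|\nabla w|\circ T_t\,dt$ everywhere. Minkowski's inequality gives
$$\|f_\epsilon-w\|_{L^2(\rho)}\le C\epsilon,\qquad\|f_\epsilon-w\|_{L^2(\mu)}\le C\epsilon^{1/2}.$$
Also $f_\epsilon\to w$ in $C^2_{\rm loc}(D)$. Using (4.5) with small $\eta$, and (4.6), we obtain
$$\|\nabla f_\epsilon-\nabla w\|_{L^2(\rho)}\to0,\qquad\epsilon\|\Delta f_\epsilon\|_{L^2(\rho)}\to0,\qquad\epsilon^{1/2}\|\nabla f_\epsilon\|_{L^2(\mu)}\to0.$$
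So the right side of (4.3) tends to zero. The left side tends to $\int(2\alpha w^2+|\nabla w|^2)\rho$. Hence $w=0$. ∎

Given $u\in\mathcal D_\mu$, apply the lemma to $u-R_\alpha(\alpha u-\frac12\Delta u)$, which lies in $\mathcal D_\mu$ by Step 2. It follows that $u$ is in the domain of $\mathcal G$. This proves (b), and also the injectivity in (a).

### Step 4. Every $\mu\in\mathcal S(b)$ occurs

Let $K=\|b\|$. By Proposition 3.1, $\mu=\varphi\,dS$ with $\varphi\in L^q$, and $N\varphi+\operatorname{div}_M(b\varphi)=0$. We construct smooth pairs satisfying
$$\tilde\varphi_k>0,\quad|\tilde J_k|\le C\tilde\varphi_k,\quad N\tilde\varphi_k+\operatorname{div}_M\tilde J_k=0,\quad(\tilde\varphi_k,\tilde J_k)\to(\varphi,b\varphi)\text{ in }L^q. \tag{4.7}$$

For a function $\psi$ on $M$, let $\ell\psi$ be the locally constant function of mean zero such that $N(\psi+\ell\psi)$ has integral zero on each component of $M$. It exists uniquely because $N$ is positive definite on locally constant functions of mean zero. The map $\ell:L^1\to L^\infty$ is bounded, and it is zero if $M$ is connected. Define
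$$\Xi(\psi,J)=-\nabla_M\Delta_M^{-1}\big(N(\psi+\ell\psi)+\operatorname{div}_MJ\big).$$
This operator has order zero, and $(\psi+\ell\psi,\,J+\Xi(\psi,J))$ always solves the equation in (4.7). Also $\ell\varphi=0$ and $\Xi(\varphi,b\varphi)=0$.

Choose smooth $\varphi_k\ge0$ tending to $\varphi$ in $L^q$, and smooth fields $a_k\to b$ almost everywhere with $\|a_k\|\le K$. Put $J_k=a_k\varphi_k$. Then $\Xi(\varphi_k,J_k)\to0$ in $L^q$. It remains to dominate this correction pointwise.

Let $C_0\ge1$ be at least twice the norm of $\Xi(\cdot,0)$ on both $L^q$ and $C^{1/2}$. For fixed $k$, put
$$\eta^{(0)}=|\Xi(\varphi_k,J_k)|,\qquad\eta^{(l+1)}=C_0^{-1}|\Xi(\eta^{(l)},0)|,\qquad\eta=\sum_{l\ge0}\eta^{(l)}.$$
The series converges in $C^{1/2}$, and
$$\|\eta\|_q\le2\|\eta^{(0)}\|_q,\qquad|\Xi(\varphi_k+\eta,J_k)|\le C_0\eta.$$
Approximating $\eta$ in $C^{1/4}$, we obtain smooth $\eta_k\ge0$ with $\eta_k\to0$ in $L^q$ and $|\Xi(\varphi_k+\eta_k,J_k)|\le C_0\eta_k+1/k$. With $\psi_k=\varphi_k+\eta_k$, set
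$$\tilde\varphi_k=\psi_k+\ell\psi_k+\|\ell\psi_k\|_\infty+1/k,\qquad\tilde J_k=J_k+\Xi(\psi_k,J_k).$$
Since $N1=0$, these satisfy (4.7) with $C=\max(K,C_0)$. Multiplying by constants tending to one, we may assume $\int_D\Pi\tilde\varphi_k=1$.

Put $b_k=\tilde J_k/\tilde\varphi_k$ and $\rho_k=\Pi\tilde\varphi_k$. For smooth $g$, the resolvent $u=R_\alpha g$ of $P^{b_k}$ is the classical solution of
$$\alpha u-\tfrac12\Delta u=g,\qquad(\nu+b_k)\cdot\nabla u=0;$$
see [GT, §6.7]. Identity (4.1) gives $\alpha\int u\rho_k=\int g\rho_k$. Thus $\rho_k\,dx$ is invariant for $P^{b_k}$.

Pass to a subsequence with $P^{b_k}\to Q$. Then $\rho\,dx$ is invariant for $Q$. By (4.2),
$$\int_D\mathbb E^{b_k}_x\Big[\int_0^t|b_k-b|(X_s)\,dL_s\Big]\rho_k(x)\,dx=\frac t2\,\|\tilde J_k-b\tilde\varphi_k\|_{L^1}\to0.$$
Since $\rho_k\to\rho>0$ locally uniformly, a further subsequence satisfies (3.6) for almost every starting point $x$. For these $x$, the law $Q_x$ is a solution for $b$. Continuity in $x$, and Lemma 3.2 with a constant sequence of fields, extend this to every $x$. This proves (a) and (c).

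### Step 5. The dichotomy

If $\mathcal S(b)$ has two points, it has a continuum by convexity. Lemma 2.2 then gives the second assertion of (d).

For the first assertion we use Krylov's selection theorem ([Kr]; [SV2, §12.2]). It applies when the solution sets are nonempty, convex and compact, have closed graph in the starting point, and are stable under conditioning and concatenation at stopping times. It says that if there is only one strong Markov selection, then every solution set is a single point. The hypotheses hold by Theorem 1, Lemma 3.2, and Lemma 2.1 with the remark following it. Part (a) completes the proof. ∎

## 5. Proof of Theorem 3

We merge finitely many smooth fields into one. Each step changes the processes very little, keeps the fields bounded, and makes them agree on a fixed fraction of the set where they may still differ.

### 5.1. Periodic profiles

For $2\pi$-periodic functions, let $\langle g\rangle$ be the mean and $Hg$ the conjugate function. For smooth real $g$, the function
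$$\mathcal Cg(\omega)=\hat g(0)+2\sum_{m\ge1}\hat g(m)e^{im\omega}$$
is holomorphic for $\operatorname{Im}\omega>0$ and has boundary values $g+iHg$. Intervals below are taken modulo $2\pi$.

**Lemma 5.1.** There are open intervals $I_0\Subset I$ and smooth periodic functions $\sigma,g_j,\psi_j$, $2\le j\le n$, depending only on $n$ and $K$, such that:

1. $\sigma=g_j=0$ on $I$, and $\psi_j$ is supported in $I_0$;
2. $\langle\sigma\rangle=1$, $0\le\sigma\le2$, $\|H\sigma\|_\infty\le1/(16K)$, and $\langle g_j\rangle=0$;
3. $\langle\psi_j\rangle=\langle\psi_jH\sigma\rangle=0$, and $\langle\psi_jHg_l\rangle=1_{\{j=l\}}$.

*Proof.* Take an even smooth function $0\le\phi\le1$, supported in $[-1,1]$ and equal to one near zero. For $l\ge1$, let $\phi_l$ be the periodization of $\phi(2^l\theta)$. For $|\theta|\le\pi$,
$$|H\phi_l(\theta)|\le C\min\big(2^l|\theta|,\,(2^l|\theta|)^{-1}\big).$$
The first bound holds because $H\phi_l$ is odd and has derivative $O(2^l)$. The second follows from the kernel of $H$ when $|\theta|\ge2^{1-l}$, and from the first bound otherwise.

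Thus $\bar\phi=m^{-1}\sum_{l=1}^m\phi_l$ satisfies $\|H\bar\phi\|_\infty\le C/m$ and $\langle\bar\phi\rangle\le1/2$. For large $m$, take $\sigma=(1-\bar\phi)/(1-\langle\bar\phi\rangle)$. It vanishes on some interval $I$.

Choose linearly independent $g_j$ of mean zero that vanish on $I$, and choose any $I_0\Subset I$. We claim that $1,H\sigma,Hg_2,\dots,Hg_n$ are linearly independent on $I_0$.

Indeed, suppose $g=t\sigma+\sum t_jg_j$ has $Hg$ constant on $I_0$. Then $\mathcal Cg$ is constant on $I_0$, hence everywhere by Schwarz reflection. So $g=0$. Taking means gives $t=0$, and then all $t_j=0$. The $\psi_j$ now exist by duality. ∎

Put $R=8K+1$. Fix $A$ so large that
$$A^{-1}R\sum_j\big(\|g_j\|_\infty+\|Hg_j\|_\infty\big)\le1/8.$$

### 5.2. One homogenization step

Let $U_0\Subset M$ be a finite disjoint union of open coordinate patches, in each of which the metric matrix has eigenvalues in $[1/4,4]$. Write $z=(z_1,\dots,z_n)$ for the coordinates on each patch, and write fields as $e=\sum e^j\partial_j$. Then
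$$|\partial_j|\le2,\qquad|e^j|\le2|e|,\qquad c:=|\nabla_Mz_1|\in[1/2,2].$$

Let $U\subset U_0$ be open, and let $b$ be a smooth field vanishing on $U$. Let $e$ be a smooth field with compact support in $U$ such that
$$|e^1|\le2K,\qquad|e^j|\le R\quad(j\ge2). \tag{5.1}$$
Choose $\zeta\in C_c^\infty(U)$ with $0\le\zeta\le1$ and $\zeta=1$ on $\operatorname{supp}e$. Define
$$J(z,\theta)=e^1(z)\sigma(\theta)+A^{-1}\sum_{j\ge2}e^j(z)g_j(\theta),\qquad r=1+\frac{HJ}{c},$$
where $H$ acts in $\theta$. Then $|HJ|\le1/4$ and $|J|\le4K+1/8$. Hence
$$r\ge1/2,\qquad|J/r|\le R. \tag{5.2}$$
For $\lambda>0$, define the smooth fields
$$s^\lambda=A\zeta c\sum_{j\ge2}\psi_j(\lambda z_1)\,\partial_j,\qquad e^\lambda=\frac Jr(z,\lambda z_1)\,\partial_1.$$
They have disjoint supports. The essential point is that, for a given $\zeta$, the large field $s^\lambda$ does not depend on $e$.

**Lemma 5.2.** $P^{\,b+s^\lambda+e^\lambda}\to P^{\,b+e}$ as $\lambda\to\infty$.

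*Proof.* Put $b^\lambda=b+s^\lambda+e^\lambda$. Then $b^\lambda-(b+e)=G(z,\lambda z_1)$, where
$$G(z,\theta)=\frac Jr\,\partial_1+A\zeta c\sum_{j\ge2}\psi_j\,\partial_j-e.$$
Lemma 5.1 gives $\langle r\rangle=1$, $\langle J\rangle=e^1$ and $Ac\langle\psi_jr\rangle=e^j$. Therefore
$$\langle rG\rangle=0. \tag{5.3}$$

We build a corrector for each Euclidean component of $G$, which we still call $G$. The holomorphic function $F=1-(i/c)\,\mathcal CJ$ has boundary values $r-iJ/c$. So $\operatorname{Re}F\ge1/2$ in the closed upper half-plane. Define $\Phi(z,\omega)$ by
$$\Phi_\omega=\frac{i\,\mathcal C(rG)}{cF},\qquad\Phi(z,i\infty)=0.$$

By (5.3), the right side is a holomorphic function of $e^{i\omega}$ that vanishes at the origin. Hence $\Phi$ is periodic and smooth up to the real axis, and it and each of its derivatives are $O(e^{-\operatorname{Im}\omega})$. It vanishes for $z\notin\operatorname{supp}\zeta$. On the real axis $ic+J/r=icF/r$, so
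$$\operatorname{Re}\big((ic+J/r)\Phi_\omega\big)=-G. \tag{5.4}$$

Near $M$, write $x=z+\delta\nu(z)$ and $\omega_0=z_1+ic(z)\delta$. Let $\chi$ be a cutoff with small support that equals one near zero. Set
$$u^\lambda(x)=\lambda^{-1}\chi(\delta)\operatorname{Re}\Phi(z,\lambda\omega_0).$$
The only term of order $\lambda$ in $\Delta u^\lambda$ is $\lambda\chi\operatorname{Re}(\Phi_{\omega\omega}\nabla\omega_0\cdot\nabla\omega_0)$. On $M$ we have $\nabla\omega_0\cdot\nabla\omega_0=|\nabla_Mz_1|^2-c^2=0$, so this product is $O(\delta)$. Consequently
$$|u^\lambda|\le C/\lambda,\qquad|\nabla u^\lambda|+|\Delta u^\lambda|\le Ce^{-\lambda\delta/4}.$$

On $U$ we have $b^\lambda\cdot\nabla z_1=J/r$. By (5.4), on all of $M$,
$$(\nu+b^\lambda)\cdot\nabla u^\lambda=-G(z,\lambda z_1)+O(1/\lambda).$$
Apply Itô's formula to $u^\lambda(X)$ under $P^{b^\lambda}_x$. Lemma 2.1 gives
$$\mathbb E\Big|\int_0^t(b^\lambda-b-e)(X_s)\,dL_s\Big|\le C_t\lambda^{-1/2}.$$
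The conclusion follows from Lemmas 2.2 and 3.2 and uniqueness for the smooth field $b+e$. ∎

Since $n\ge2$, the same construction is available with $z_1$ and $z_2$ exchanged.

### 5.3. Iteration

By Lemma 2.2, the set $\{P^a:a\text{ smooth},\ \|a\|\le K\}$ has a finite $\varepsilon/3$-net. Cover the supports of the corresponding fields, up to a null set, by a set $U_0$ as in §5.2. Multiply these fields by cutoffs in $C_c^\infty(U_0)$ increasing to one.

By (★), we obtain a finite set $\mathcal A$ of smooth fields, bounded by $K$ and compactly supported in $U_0$, whose processes form an $\varepsilon/2$-net. It suffices to find one field $b$ that has a Markov solution within $\varepsilon/4$ of $P^a$ for each $a\in\mathcal A$.

We construct open sets $U_k$, smooth fields $b_k$ vanishing on $U_k$, and smooth fields $e_k^a$ compactly supported in $U_k$. Start with $b_0=0$ and $e_0^a=a$, which satisfy (5.1).

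At an even step $k$, choose one $\zeta\in C_c^\infty(U_k)$, $0\le\zeta\le1$, equal to one on the supports of all the $e_k^a$. Put
$$b_{k+1}=b_k+s^\lambda,\qquad e_{k+1}^a=(e_k^a)^\lambda,\qquad U_{k+1}=\{z\in U_k:\ \zeta(z)>0,\ \lambda z_1\notin\overline{I_0}\}.$$
At odd steps, exchange $z_1$ and $z_2$.

By Lemma 5.1(1), $b_{k+1}$ vanishes on $U_{k+1}$ and $e_{k+1}^a$ is compactly supported in $U_{k+1}$. Also $\overline{U_{k+1}}\subset U_k$.

The field $e_{k+1}^a$ has only one nonzero component, bounded by $R$ according to (5.2). Its component in the *next* direction of oscillation is zero. So the version of (5.1) needed at the next step holds, with the same constants.

Let $\vartheta=1-|I_0|/(4\pi)<1$. By Lemma 5.2 and the Riemann–Lebesgue lemma, we can take $\lambda$ at step $k$ so large that $|U_{k+1}|\le\vartheta|U_k|$ and
$$\operatorname{dist}\big(P^{\,b_{k+1}+e_{k+1}^a},\,P^{\,b_k+e_k^a}\big)\le2^{-k-3}\varepsilon\quad\text{for all }a\in\mathcal A. \tag{5.5}$$

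The set $\Sigma=\bigcap_kU_k=\bigcap_k\overline{U_k}$ is compact and has measure zero. The increments $b_{k+1}-b_k$ vanish outside the disjoint sets $U_k\setminus U_{k+1}$. Hence $b=\lim b_k$ exists pointwise, equals $b_k$ outside $U_k$, and is smooth off $\Sigma$.

The field $b$ and all the fields $b_k+e_k^a$ are bounded by
$$K_*=\max\Big(2R,\ 4A\sum_j\|\psi_j\|_\infty\Big),$$
which depends only on $d$ and $K$.

For every $a\in\mathcal A$ we have $b_k+e_k^a=b$ outside $U_k$, so these fields converge to $b$ almost everywhere. By (5.5), their processes converge to a family $Q^a$ within $\varepsilon/4$ of $P^a$. By (★), $Q^a$ is a Markov solution for $b$. ∎

## 6. Proof of Corollary 4

**(a)** Let $d\ge3$. Choose a smooth field $a$ with $\|a\|\le1$ and $\operatorname{div}_Ma\not\equiv0$. A multiple of surface measure belongs to $\mathcal S(0)$ but not to $\mathcal S(a)$, so $P^a\ne P^0$. For small $\varepsilon$, Theorem 3 gives two distinct Markov solutions $Q^a,Q^0$ for one field. Theorem 2(d) gives a continuum.

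In the unit disc, write $b=\beta\,\partial_\theta$ and let $\mu\in\mathcal S(b)$. It has a density $\varphi\in L^q$. Testing (1.4) with $z^m$ gives
$$\int e^{im\theta}(1-i\beta)\varphi\,d\theta=0\qquad(m\ge1).$$
So $F=\Pi[(1-i\beta)\varphi]$ belongs to the Hardy space $H^q$ and has positive real part. Its boundary values are nonzero almost everywhere. Thus $\arg F$ is the bounded harmonic function with boundary values $-\arctan\beta$, as in [BCMR].

This determines $F$ up to a positive factor, so $\mathcal S(b)$ is a single point. Theorem 2(d) gives uniqueness in law.

**(b)** Let $Q$ be a Markov solution in $\mathbb H$, started at $(y,0)$. Then $L_t=-\min_{s\le t}B^d_s$. Put $\tau_l=\inf\{t:L_t>l\}$, and let $Y_l$ and $Z_l$ be the first $n$ coordinates of $X_{\tau_l}$ and $B_{\tau_l}$.

By the strong Markov property of $B$, the process $Z$ is a Lévy process in the time-changed filtration, with $\mathbb Ee^{i\xi\cdot Z_l}=e^{-l|\xi|}$. This is Spitzer's representation of the Cauchy process. Changing variables in (1.1) gives
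$$Y_l=y+Z_l+\int_0^lb(Y_s)\,ds.$$
Existence now follows from Theorem 1. By (1.3), these solutions spend zero time in each null set.

The process $Y$ is Markov; call its semigroup $T^Q_l$. For $f\in C_b$ and uniformly bounded fields, $T_l^Qf(y)$ is jointly continuous in $(Q,y)$. Indeed, by Lemma 2.1, convergence of the laws of $X$ implies convergence of the laws of $(X,L)$. Also, a fixed $l$ is almost surely a continuity point of $\tau$.

Let $n\ge2$. Choose a smooth field $a$ with $\|a\|\le1$, and $f\in C_c^\infty$ with $a(0)\cdot\nabla f(0)\ne0$. By Itô's formula,
$$T_l^{P^a}f(0)-T_l^{P^0}f(0)=l\,a(0)\cdot\nabla f(0)+o(l).$$
Fix $l$ for which this is nonzero. For small $\varepsilon$, Theorem 3 gives a field $b$ and Markov solutions $Q^a,Q^0$ for $b$ with
$$T_l^{Q^a}f(0)\ne T_l^{Q^0}f(0).$$

Suppose that their traces had the same law from some point $y$. By the Markov property, the two functions $T_l^{Q^a}f$ and $T_l^{Q^0}f$ would agree almost everywhere under the law of $Y_s$, for every $s>0$. The supports of these laws have dense union, because $|Y_s-y-Z_s|\le K_*s$ and $Z_s$ has full support. By continuity, the two functions would agree at $0$, a contradiction. ∎

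## References

[ADHRS] A. Arroyo-Rabasa, G. De Philippis, J. Hirsch, F. Rindler, A. Skorobogatova, *Higher integrability for measures satisfying a PDE constraint*, arXiv:2106.03077.

[BCMR] K. Burdzy, Z.-Q. Chen, D. Marshall, K. Ramanan, *Obliquely reflected Brownian motion in nonsmooth planar domains*, Ann. Probab. 45 (2017), 2971–3037.

[CMP] P.-É. Chaudru de Raynal, S. Menozzi, E. Priola, *Weak well-posedness of multidimensional stable driven SDEs in the critical case*, arXiv:2001.04211.

[DI] P. Dupuis, H. Ishii, *SDEs with oblique reflection on nonsmooth domains*, Ann. Probab. 21 (1993).

[F] W. Feller, *The parabolic differential equations and the associated semi-groups of transformations*, Ann. of Math. 55 (1952).

[GRS] A. Guerra, B. Raiţă, M. Schrecker, *Compensation phenomena for concentration effects via nonlinear elliptic estimates*, arXiv:2112.10657.

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.

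[KN] C. Kenig, N. Nadirashvili, *On optimal estimates for some oblique derivative problems*, J. Funct. Anal. 187 (2001).

[Ko] T. Komatsu, *On the martingale problem for generators of stable processes with perturbations*, Osaka J. Math. 21 (1984).

[KR] W. Kang, K. Ramanan, *Characterization of stationary distributions of reflected diffusions*, Ann. Appl. Probab. 24 (2014).

[Kr] N. V. Krylov, *On the selection of a Markov process from a system of processes and the construction of quasi-diffusion processes*, Math. USSR Izv. 7 (1973).

[L] G. Lieberman, *Local estimates for subsolutions and supersolutions of oblique derivative problems for general second order elliptic equations*, Trans. Amer. Math. Soc. 304 (1987), 343–353.

[N] N. Nadirashvili, *Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators*, Ann. Scuola Norm. Sup. Pisa 24 (1997).

[S] M. Safonov, *Nonuniqueness for second-order elliptic equations with measurable coefficients*, SIAM J. Math. Anal. 30 (1999).

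[SV1] D. Stroock, S. R. S. Varadhan, *Diffusion processes with boundary conditions*, Comm. Pure Appl. Math. 24 (1971).

[SV2] D. Stroock, S. R. S. Varadhan, *Multidimensional Diffusion Processes*, Springer, 1979.

[T] M. Tsuchiya, *On the stochastic differential equation for a two-dimensional Brownian motion with boundary condition*, J. Math. Soc. Japan 32 (1980).

[Ta] M. Taylor, *Partial Differential Equations II, III*, Springer, 1996.

[TTW] H. Tanaka, M. Tsuchiya, S. Watanabe, *Perturbation of drift-type for Lévy processes*, J. Math. Kyoto Univ. 14 (1974).

[W] A. D. Wentzell, *On boundary conditions for multidimensional diffusion processes*, Theory Probab. Appl. 4 (1959).

[Wa] S. Watanabe, *On stochastic differential equations for multi-dimensional diffusion processes with boundary conditions*, J. Math. Kyoto Univ. 11 (1971), 169–180.

[Y] K. Yano, *Extensions of diffusion processes on intervals and Feller's boundary conditions*, arXiv preprint (2012); Osaka J. Math. 51 (2014).
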